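# Runge approximation in Banach spaces without unconditional structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Lempert's Runge approximation hypothesis for every Banach space with a Schauder basis. More generally, in a separable space that has the bounded approximation property or is UMD, every holomorphic map on the unit ball is a uniform limit of entire maps on each smaller ball. As a by-product, we solve the Levi problem in all separable UMD spaces, including those without the approximation property.

## 1. Background and results

All spaces are complex, and $V$ is an arbitrary Banach space. We write $B$ for the closed unit ball of $X$, $B_E=B\cap E$, and $\|h\|_S=\sup_S\|h\|$. A map is *approximable on $S$* if it is a uniform limit on $S$ of entire maps $X\to V$. Integrals over the circle $\mathbb T$ use normalized measure. We use freely that a limit of holomorphic maps, uniform on compact sets, is holomorphic [Mu].

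A separable space has the *bounded approximation property* (BAP) if some sequence of finite rank operators converges pointwise to the identity. Every space with a Schauder basis has BAP. By theorems of Burkholder and Bourgain, $X$ is *UMD* exactly when the projection $P_-$ onto negative Fourier frequencies is bounded on $L^2(\mathbb T;X)$. We take this as the definition.

### Previous results

**The Runge problem.** Lempert asked whether a holomorphic function on the open unit ball is approximable on $rB$, $r<1$. Taylor series do not suffice, since the function may be unbounded on $rB$. Positive answers are known for:

- $\ell^1$ (Lempert [L1]) and $\ell^1$-sums of finite-dimensional spaces (Patyi [P1]);
- spaces with an unconditional basis (Lempert [L2], Josefson [J2]);
- spaces with an unconditional finite-dimensional decomposition (Meylan [Me]).

For a general norm, these results give sufficiently small $r$. For general spaces with a Schauder basis, the existence of even one such $r>0$ is an unproved hypothesis in [L3]. Patyi [P2, P3] later obtained domination and cohomology vanishing theorems by avoiding that hypothesis.

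**The Levi problem.** Pseudoconvex domains are domains of existence in spaces with a basis (Gruman–Kiselman [GK]) and in separable spaces with BAP (Noverraz [N]). This can fail in nonseparable spaces (Josefson [J1]).

These are the strongest results I know. The references are from memory.

### New results

**Theorem A.** *Let $X$ be a separable Banach space that has BAP or is UMD. Every holomorphic map from the open unit ball of $X$ to $V$ is approximable on $rB$, for every $0<r<1$.*

This settles Lempert's hypothesis for all spaces with a basis, with every equivalent norm and every radius. It covers $C[0,1]$ and $L^1[0,1]$, which do not embed in any space with an unconditional finite-dimensional decomposition.

**Theorem B.** *Every pseudoconvex open subset of a separable UMD space is the domain of existence of a holomorphic function.*

Both theorems apply to all closed subspaces and quotients of $L^p[0,1]$, $1<p<\infty$. These include spaces without the approximation property, constructed by Davie and Szankowski. I do not settle either problem for arbitrary separable spaces.

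Theorem A also gives an Oka–Weil theorem for noncompact sets.

**Corollary C.** *Let $X$ be separable with BAP, $\Omega\subset X$ open, and $F$ a holomorphic map from $\Omega$ to a Banach space. Suppose the closure in $X$ of $\Pi=\{x\in\Omega:\|F(x)\|<1\}$ lies in $\Omega$. Then every $f\in\mathcal O(\Pi,V)$ can be approximated by elements of $\mathcal O(\Omega,V)$, uniformly on any bounded subset of $\{\|F\|\le r\}$, $r<1$.*

### Relation to the source

Zerhusen [Z, Lemma 6.2], building on [L3], expands a function by its degree $m$ in the infinite-dimensional tail variable. Cauchy's estimate costs $\delta^{-m}$, and he pays for this with a factor $\psi^{\otimes(\alpha m+\beta)}$ whose exponent is linear in $m$. This changes the function, so it gives domination only.

One of our steps resembles this: we attach the factor $\zeta^{-\alpha m}$, where $\zeta$ is an auxiliary variable. The original function is then a residue at $\zeta=1$, and a similar balance of exponents gives an additive splitting (Lemma 2). We finish by adapting Lempert's descent argument, as used in [Z, §3]. For UMD spaces we also construct a substitute for the missing finite rank operators.

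## 2. A finite-dimensional lemma

The following is a quantitative form of Oka's device of passing to a polydisc.

**Lemma 1.** *Let $E\subset X$ be finite-dimensional and $a>1$. There are $\ell_1,\dots,\ell_\nu\in X^*$ of norm at most $1$ and a constant $C$ such that every $\varphi\in\mathcal O(E,V)$ has an expansion*
$$\varphi=\sum_{\gamma\in\mathbb N_0^\nu}c_\gamma(\varphi)\,\ell^\gamma\ \text{ on }E,\qquad \|c_\gamma(\varphi)\|\le C(a/s)^{|\gamma|}\|\varphi\|_{sB_E}\quad(s>0).$$
*Here $c_\gamma(\varphi)$ is a fixed linear combination of the derivatives of order $|\gamma|$ of $\varphi$ at $0$.*

*Proof.* Put $b=a^{1/3}$. By compactness and Hahn–Banach, choose the $\ell_i$ with $\max_i|\ell_i(z)|\ge\|z\|/b$ on $E$. Let $\Delta\subset\mathbb C^\nu$ be the open unit polydisc. By Cartan's Theorem B, restriction $\mathcal O(\Delta)\to\mathcal O(\Delta\cap\ell(E))$ is onto. By the open mapping theorem, there is $C_0$ such that every function bounded by $1$ has an extension bounded by $C_0$ on $b^{-1}\overline\Delta$.

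Let $P$ be a scalar $n$-homogeneous polynomial on $E$ with $\|P\|_{B_E}\le1$. Then $P\circ\ell^{-1}$ is bounded by $b^n$ on $\Delta\cap\ell(E)$. Extending it and taking the Taylor terms of degree $n$ gives
$$P=\sum_{|\gamma|=n}c_\gamma\ell^\gamma,\qquad |c_\gamma|\le C_0b^{2n}.\tag{1}$$

The space of $n$-homogeneous polynomials has dimension $D\le(n+1)^{\dim E}\le C_1b^n$. Choose $z_1,\dots,z_D\in B_E$ maximizing the modulus of the evaluation determinant of a basis. By Cramer's rule, the associated Lagrange polynomials satisfy $\|P_k\|_{B_E}\le1$. Expand each $P_k$ as in (1), with coefficients $c_{\gamma k}$.

The $n$-th Taylor term of $\varphi$ is $\varphi_n=\sum_k\varphi_n(z_k)P_k$. Set $c_\gamma(\varphi)=\sum_kc_{\gamma k}\varphi_n(z_k)$ for $|\gamma|=n$. Cauchy's estimate $\|\varphi_n(z_k)\|\le s^{-n}\|\varphi\|_{sB_E}$ finishes the proof. ∎

## 3. Approximation

A *tail system* on $X$ consists of finite-dimensional subspaces $E_j$, seminorms $p_j$, and maps $R_j$ of $\mathcal O(X\times X,V)$ into itself, $j\ge1$, with the following properties.

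- **(T1)** $p_j\le\lambda\|\cdot\|$ with $\lambda$ independent of $j$, and $p_j\to0$ pointwise.
- **(T2)** If $u(x,\cdot)$ is constant on $y+E_j$, then $R_ju(x,y)=u(x,y)$.
- **(T3)** $\|R_ju(x,y)\|\le A_j\sup\{\|u(x,w)\|:\|w\|\le p_j(y)\}$, with $A_j$ independent of $u,x,y$.

By (T1), $p_j\to0$ uniformly on compact sets.

If finite rank operators $T_j$ converge pointwise to the identity, then
$$E_j=T_jX,\qquad p_j(y)=\|y-T_jy\|,\qquad R_ju(x,y)=u(x,y-T_jy)$$
is a tail system. In §4 we construct one on every separable UMD space. So it suffices to prove Theorem A for a separable space with a tail system, which we now fix.

Call a bounded, convex, balanced neighbourhood of $0$ a *body*.

**Lemma 2 (splitting).** *Let $S$ be a body and $\delta>0$. There are compact sets $K_j\subset S+2\delta B$ and constants $C_j$ such that, for each $j$, every entire $h:X\to V$ is a sum $h'+h''$ of entire maps satisfying:*

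1. *$\|h'\|_S\le C_j\|h\|_{K_j+\delta B}$;*
2. *$\|h''\|_L\le C_j\|h\|_{K_j+\delta B}$ for every compact $L\subset X$, provided $j\ge j(L)$.*

*The threshold $j(L)$ does not depend on $h$.*

*Proof.* Choose $a>1$ so close to $1$ that $S'=\overline{aS+\delta B}$ satisfies $a^2S'\subset S+2\delta B$. Put $K_j=E_j\cap a^2S'$. Apply Lemma 1 to $E_j$, using the equivalent norm with unit ball $S'$, and define
$$u(x,w)=\sum_\gamma c_\gamma\big(h(w+\cdot)|_{E_j}\big)\,\ell(x-w)^\gamma .$$
Taking $s$ large in Lemma 1 shows that the series converges uniformly on compact sets. Thus $u$ is entire. Also $u(x,w)=h(x)$ whenever $x-w\in E_j$.

If $x\in aS$ and $\|w\|\le\delta$, then $|\ell_i(x-w)|\le1$. Taking $s=a^2$ bounds $\|u(x,w)\|$ by a constant times $\|h\|_{K_j+\delta B}$. By (T2) and (T3), the entire map $H=R_ju$ satisfies $H(x,x)=h(x)$ and
$$\|H(x,y)\|\le C_j'\|h\|_{K_j+\delta B}\qquad(x\in aS,\ p_j(y)\le\delta).\tag{2}$$

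Choose a positive integer $\alpha$, **independent of $j$**, with $a^{-\alpha}\lambda\sup_S\|x\|\le\delta$. Define the entire maps
$$h'(x)=\frac1{2\pi i}\oint_{|\zeta|=a}\frac{H(\zeta x,\zeta^{-\alpha}x)}{\zeta-1}\,d\zeta,\qquad h''=h-h'.$$
For $x\in S$, estimate (2) applies on the contour. This gives assertion 1 with $C_j=C_j'a/(a-1)$.

The residue at $\zeta=1$ is $h(x)$. Hence, for every $0<s<1$,
$$h''(x)=\frac1{2\pi i}\oint_{|\zeta|=s}\frac{H(\zeta x,\zeta^{-\alpha}x)}{1-\zeta}\,d\zeta .$$
Given $L$, choose $s\le1/2$ with $sL\subset S$. Then choose $j(L)$ so that $p_j\le s^\alpha\delta$ on $L$ for $j\ge j(L)$. Estimate (2) now applies on this contour and gives assertion 2. ∎

**Lemma 3 (reduction).** *Let $S$ be a body, $\delta>0$, and $f$ holomorphic on an open set containing $S+3\delta B$. If $f$ is approximable on $K+\delta B$ for every compact $K\subset S+2\delta B$, then $f$ is approximable on $S$.*

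*Proof.* Take $K_j$ and $C_j\ge1$ from Lemma 2. Enlarging them, we may assume that both increase with $j$, and that $K_j$ contains the first $j$ terms of a dense sequence in $S$. Given $\varepsilon>0$, choose entire $g_j$ with
$$\|f-g_j\|_{K_j+\delta B}\le\varepsilon2^{-j}/C_j.$$
Each point of $S$ lies in $K_j+\delta B$ for large $j$, so $g_j\to f$ pointwise on $S$.

Split $g_{j+1}-g_j=h_j'+h_j''$ by Lemma 2 with index $j$. Then $\|h_j'\|_S\le2\varepsilon2^{-j}$. For compact $L$ and $j\ge j(L)$, also $\|h_j''\|_L\le2\varepsilon2^{-j}$. Therefore
$$g=g_1+\sum_jh_j''$$
is entire. On $S$ we have $f-g=\sum_jh_j'$, so $\|f-g\|_S\le2\varepsilon$. ∎

**Proof of Theorem A, given a tail system.** Suppose $f$ is not approximable on $S_0=rB$. Choose $\delta_n>0$ with
$$r'=r+3\sum_{n\ge1}\delta_n<1.$$

Suppose inductively that $f$ is not approximable on a body $S_{n-1}\subset(r+3\sum_{k<n}\delta_k)B$. By Lemma 3, there is a compact $K\subset S_{n-1}+2\delta_nB$ such that $f$ is not approximable on $K+\delta_nB$. Let $L_n$ be the convex balanced hull of $K$, which is totally bounded. Then $f$ is not approximable on the body
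$$S_n=L_n+\delta_nB\subset S_{n-1}+3\delta_nB,$$
and the induction continues.

For $m>n$ we have $L_m\subset L_n+3(\sum_{k\ge n}\delta_k)B$. Hence $\bigcup_nL_n$ is totally bounded. Its closure $L$ is a compact balanced subset of $r'B$.

Choose $a>1$ with $ar'<1$. Since $f$ is locally bounded, it is defined and bounded on $a(L+\eta B)$ for some $\eta>0$. By Cauchy's estimates, its Taylor series at $0$ converges uniformly on $L+\eta B$. This set contains $S_n$ for large $n$, a contradiction. ∎

The BAP case of Theorem A is now proved.

## 4. A substitute for projections in UMD spaces

Suppose $\|P_-\|\le\beta$ on $L^2(\mathbb T;X)$. The same bound holds for closed subspaces of $X$ and, by lifting simple functions, for quotients. We use two classical theorems.

**Poletsky [Po].** If $U:\mathbb C^d\to[-\infty,\infty)$ is upper semicontinuous, then
$$\Psi(v)=\inf\Big\{\int_{\mathbb T}U\circ\sigma:\ \sigma\text{ holomorphic near the closed disc},\ \sigma(0)=v\Big\}$$
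is plurisubharmonic or identically $-\infty$.

**Hörmander–Bombieri [H, Theorem 4.4.4].** If $\Psi$ is plurisubharmonic on $\mathbb C^d$ and $e^{-2\Psi}$ is integrable near $0$, there is an entire $m$ with $m(0)=1$ and $\int|m|^2e^{-2\Psi}(1+|v|^2)^{-3d}<\infty$.

A projection $\pi$ of $X$ onto $E$ would give the function $e^{\xi(\pi x)}$ on $E^*\times X$. The next lemma gives a replacement whose growth rate is independent of $E$.

**Lemma 4.** *Put $\kappa=2\beta+4$. For every finite-dimensional $E\subset X$ there is an entire function $M$ on $E^*\times X$ such that*
$$M(\xi,x+z)=e^{\xi(z)}M(\xi,x)\quad(z\in E),\qquad M(0,x)=M(\xi,0)=1,$$
$$|M(\xi,x)|\le C_E\,e^{\kappa\|\xi\|\|x\|}.$$
*In the variable $x$, it is invariant under translation by a closed subspace $N'$ of finite codimension.*

*Proof.* Choose finitely many functionals of norm at most $1$ with $\max_i|\ell_i(z)|\ge\|z\|/2$ on $E$, and let $N'$ be their common kernel. Passing to $X/N'$ changes the norms on $E$ and $E^*$ by at most a factor $2$. So it suffices to treat finite-dimensional $X$, with $\beta+2$ in place of $\kappa$. Write $X=E\oplus F$ and $b=\beta+1$.

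*Step 1: an inequality for discs.* Let $\xi$ and $y$ be holomorphic near the closed disc, with values in $E^*$ and $F$. Let $z:\mathbb T\to E$ be bounded and measurable, and put $x=y+z$. We claim that
$$\Big|\int_{\mathbb T}\xi(z)\Big|\le b\int_{\mathbb T}\|\xi\|\|x\|+\|\xi(0)\|\|y(0)\|.\tag{3}$$

For $\eta>0$, take an outer function $\theta$ with $|\theta|^2=(\|\xi\|+\eta)/(\|x\|+\eta)$ on $\mathbb T$. Both $\theta$ and $1/\theta$ lie in $H^\infty$. Put $\tilde\xi=\xi/\theta$. Since $\tilde\xi$ has no negative frequencies,
$$\int\xi(z)=\int\big\langle\tilde\xi,P_-(\theta z)\big\rangle+\Big\langle\tilde\xi(0),\int\theta z\Big\rangle.$$
Since $\theta y$ is holomorphic, $P_-(\theta z)=P_-(\theta x)$ and $\int\theta z=\int\theta x-\theta(0)y(0)$. Using $\|\tilde\xi(0)\|\le\|\tilde\xi\|_2$, we get
$$\Big|\int\xi(z)\Big|\le(\beta+1)\|\tilde\xi\|_2\|\theta x\|_2+\|\xi(0)\|\|y(0)\|.$$
Both $\|\tilde\xi\|_2^2$ and $\|\theta x\|_2^2$ are at most $\int(\|\xi\|+\eta)(\|x\|+\eta)$. Letting $\eta\to0$ proves (3).

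*Step 2: a plurisubharmonic weight.* On $E^*\times F$ define the upper semicontinuous function
$$U(\xi,y)=\inf_{z\in E}\big(b\|\xi\|\|y+z\|-\operatorname{Re}\xi(z)\big).$$
It is the decreasing limit of the minima $U_k$ over the first $k$ terms of a dense sequence in $E$. On the boundary of a disc $(\xi,y)$, the minimum $U_k$ is attained by a finitely valued measurable $z$. So (3) gives
$$\int_{\mathbb T} U_k(\xi,y)\ge-\|\xi(0)\|\|y(0)\|.$$
By monotone convergence, the same holds for $U$. Poletsky's theorem therefore gives a plurisubharmonic $\Psi$ with
$$-\|\xi\|\|y\|\le\Psi(\xi,y)\le U(\xi,y).$$

*Step 3: the function $M$.* As $\Psi$ is locally bounded below, the Hörmander–Bombieri theorem applies. With the resulting $m$, put
$$M_0(\xi,y+z)=e^{\xi(z)}m(\xi,y)\qquad(y\in F,\ z\in E).$$
This function has the required translation rule, and $M_0(0,0)=1$. For $x=y+z$, the inequality $\Psi\le U$ gives
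$$|M_0(\xi,x)|e^{-b\|\xi\|\|x\|}\le|m(\xi,y)|e^{-\Psi(\xi,y)}.$$
Writing $\tau=1+\|\xi\|+\|x\|$, we conclude that $|M_0|^2e^{-2b\|\xi\|\|x\|}\tau^{-k}$ is integrable on $E^*\times X$ for large $k$.

Apply the sub-mean inequality on the product of the balls of radius $1/\tau$ about $\xi$ and $x$. On that set, the product of the two norms is at most $\|\xi\|\|x\|+2$. We obtain, for some $C$ and $k'$,
$$|M_0(\xi,x)|\le C\tau^{k'}e^{b\|\xi\|\|x\|}.\tag{4}$$

Now put $M(\xi,x)=\int_{\mathbb T}M_0(\xi/\omega,\omega x)\,d\omega$. Averaging preserves (4) and the translation rule. The mean value property gives $M(0,x)=M(\xi,0)=1$.

The identity $M(\xi/\omega,\omega x)=M(\xi,x)$ holds for $|\omega|=1$, hence for all $\omega\ne0$. So in estimating $M$ we may assume $\|\xi\|=\|x\|=t$. Since $(1+2t)^{k'}\le C'e^{t^2}$, we get $|M|\le C''e^{(b+1)\|\xi\|\|x\|}$. ∎

As in the Ehrenpreis–Martineau theorem, we now regard $M(\cdot,x)$ as the Laplace transform of an analytic functional.

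**Proposition 5.** *Put $\Lambda_0=12\kappa$. For every finite-dimensional $E\subset X$ there is a linear extension operator $Q:\mathcal O(E,V)\to\mathcal O(X,V)$ that fixes constants, commutes with translations by $E$, and satisfies*
$$\|Q\varphi(x)\|\le C_E\sup\{\|\varphi(z)\|:z\in E,\ \|z\|\le\Lambda_0\|x\|\}.\tag{5}$$
*All $Q\varphi$ are invariant under a fixed closed subspace $N'$ of finite codimension. If $\varphi_w(z)$ is entire in $(w,z)$, with $w$ in a Banach space, then $Q\varphi_w(x)$ is entire in $(w,x)$.*

*Proof.* A polynomial $\varphi$ on $E$ defines a constant coefficient differential operator on $E^*$, characterized by $\varphi(\partial_\xi)e^{\xi(z)}=\varphi(z)e^{\xi(z)}$. Put
$$Q\varphi(x)=\varphi(\partial_\xi)M(\xi,x)\big|_{\xi=0}.$$
By Lemma 4, $Q$ fixes constants, $Q\varphi=\varphi$ on $E$, and $Q\varphi$ is $N'$-invariant. The identity
$$\varphi(\partial_\xi)\big(e^{\xi(z)}M\big)=e^{\xi(z)}\varphi(z+\partial_\xi)M$$
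shows that $Q$ commutes with translations by $E$.

Take the $\ell_i$ from Lemma 1 with $a=2$. Then $Q(\ell^\gamma)(x)=\partial_t^\gamma M(\sum t_i\ell_i|_E,x)|_{t=0}$. For $x\ne0$, apply Cauchy's estimate with radii $\gamma_i/(\kappa\|x\|)$, omitting the variables with $\gamma_i=0$. On this polydisc $|M|\le Ce^{|\gamma|}$. Since $\gamma_i!\le\gamma_i^{\gamma_i}$,
$$|Q(\ell^\gamma)(x)|\le C(3\kappa\|x\|)^{|\gamma|}.$$
By continuity this also holds at $x=0$.

For entire $\varphi$, define $Q\varphi=\sum_\gamma c_\gamma(\varphi)Q(\ell^\gamma)$. This agrees with the previous definition on polynomials. By Lemma 1, the series converges uniformly on compact sets, also in the presence of a parameter $w$. Taking $s=12\kappa\|x\|$ gives (5). The remaining properties pass from polynomials to entire maps by (5) and Taylor approximation. ∎

**End of the proof of Theorem A.** Let $X$ be separable and UMD. Choose increasing finite-dimensional subspaces $E_j$ with dense union, with operators $Q_j$ from Proposition 5. Define
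$$p_j(y)=(\Lambda_0+1)\operatorname{dist}(y,E_j),\qquad R_ju(x,y)=Q_j\big[z\mapsto u(x,y-z)\big](y).$$
The map $R_ju$ is entire, and (T1) is clear. Property (T2) holds because $Q_j$ fixes constants.

Since $Q_j$ commutes with translations by $E_j$, the value $R_ju(x,y)$ is unchanged when an element of $E_j$ is added to $y$. We may therefore assume $\|y\|=\operatorname{dist}(y,E_j)$, and then (5) gives (T3). So $X$ has a tail system, and §3 applies. ∎

## 5. The Levi problem

We need a local version of Proposition 5 that also respects finitely many given coordinates.

**Lemma 6.** *Let $X$ be UMD and $\Lambda=3(\Lambda_0+1)$. Given a finite-dimensional subspace $E'$ and a closed subspace $N$ of finite codimension, there are a finite-dimensional $E\supset E'$, a closed $N'$ of finite codimension, and $C\ge1$ with the following property. Put*
$$Z(x)=\{z\in E\cap(x+N):\|z-x\|\le\Lambda\operatorname{dist}(x,E)\}.$$
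*For each open $W\subset E$, the set $\widetilde W=\{x:Z(x)\subset W\}$ is open, and there is a linear extension operator $P:\mathcal O(W)\to\mathcal O(\widetilde W)$ such that $P1=1$, the derivative of $P\varphi$ vanishes on $N'$, and*
$$|P\varphi(x)|\le C\|\varphi\|_{Z(x)}.\tag{6}$$

*Proof.* Lift a finite $1/4$-net of the unit ball of $X/N$ to vectors of norm at most $3/2$. Let $E$ be spanned by these vectors and $E'$. Summing a geometric series shows that every $x$ can be written as $z+n$, with $z\in E$, $n\in N$ and $\|z\|\le2\|x\|$. By first subtracting a nearest point of $E$, we can instead arrange that $\|n\|\le3\operatorname{dist}(x,E)$.

Apply Proposition 5 to $E\cap N\subset N$, obtaining $Q$ and $N'\subset N$. For entire $\varphi$ on $E$, put
$$P\varphi(z+n)=Q\big[\varphi(z+\cdot)|_{E\cap N}\big](n).$$
This is independent of the decomposition because $Q$ commutes with translations by $E\cap N$. It is entire because $z$ and $n$ can be chosen to depend continuously and linearly on $x$. It is $N'$-invariant, extends $\varphi$, and satisfies $P1=1$. Using a decomposition with $\|n\|\le3\operatorname{dist}(x,E)$ in (5) gives (6).

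Each $Z(x)$ is nonempty, compact and convex. If $x_k\to x$ and $z_k\in Z(x_k)$, then a subsequence of $(z_k)$ converges to a point of $Z(x)$. Hence, for $x\in\widetilde W$, a compact convex neighbourhood $Z'\subset W$ of $Z(x)$ contains $Z(x')$ for all $x'$ near $x$. In particular $\widetilde W$ is open.

Given $\varphi\in\mathcal O(W)$, choose polynomials $\varphi_k\to\varphi$ uniformly on $Z'$. By (6), $P\varphi_k$ converges uniformly near $x$, and the limit is independent of all choices. This defines $P\varphi$ with the stated properties. ∎

**Proof of Theorem B.** We follow the induction of Gruman and Kiselman, with Lemma 6 replacing the basis projections. Assume $\emptyset\ne\Omega\ne X$, and put $d(x)=\min\{1,\operatorname{dist}(x,X\setminus\Omega)\}$. By pseudoconvexity, $-\log d$ is plurisubharmonic on $\Omega$ and all finite-dimensional sections of $\Omega$ are pseudoconvex [Mu].

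We use the following fact [H, Theorems 4.3.2 and 4.3.4]. Let $W\subset\mathbb C^n$ be pseudoconvex, and let $L\subset W$ be compact and equal to its plurisubharmonic hull. Then $L$ is $\mathcal O(W)$-convex, and functions holomorphic near $L$ are uniform limits on $L$ of elements of $\mathcal O(W)$.

Let $(q_j)_{j\ge1}$ list a countable dense subset of $\Omega$, with each point repeated infinitely often. Let $D_j$ be the open ball about $q_j$ of radius $\operatorname{dist}(q_j,X\setminus\Omega)$.

We construct increasing finite-dimensional subspaces $E_j$, closed subspaces $N_j$ of finite codimension, points $z_j\in D_j\cap E_j$, and holomorphic functions $f_j$ on
$$\Omega_j=\{x\in\Omega:\Lambda\operatorname{dist}(x,E_j)<d(x)\}$$
whose derivatives vanish on $N_j$. Start with $E_0=0$, $N_0=X$ and $f_0=0$.

*Inductive step.* Choose $\rho_j\ge j+1$, larger than all earlier $\rho_i$, so that $z_1,\dots,z_j$ lie in
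$$S_j=\Big\{x:\ \|x\|\le\rho_j,\ \ d(x)\ge\frac1{\rho_j},\ \ \operatorname{dist}(x,E_j)\le\frac{d(x)}{8\Lambda^2}\Big\}.$$
Choose $z_{j+1}\in D_{j+1}$ with $d(z_{j+1})<1/(2\rho_j)$. Apply Lemma 6 to $\operatorname{span}(E_j,q_{j+1},z_{j+1})$ and $N_j$, obtaining $E_{j+1}$, $N_{j+1}$, $C$ and $P$. Put $W=\Omega\cap E_{j+1}$ and
$$L=\Big\{z\in W:\ \|z\|\le\rho_j+1,\ \ d(z)\ge\frac1{2\rho_j},\ \ \frac{\operatorname{dist}(z,E_j)}{d(z)}\le\frac1{2\Lambda}\Big\}.$$
This compact subset of $\Omega_j$ does not contain $z_{j+1}$. It equals its plurisubharmonic hull in $W$, because $\|\cdot\|$, $-\log d$ and $\operatorname{dist}(\cdot,E_j)/d$ are plurisubharmonic. Hence there is $\varphi\in\mathcal O(W)$ with
$$\|\varphi-f_j\|_L\le2^{-j}/C,\qquad|\varphi(z_{j+1})|\ge j+1.$$
Indeed, approximate $f_j$ on $L$, then add a high power of a function with modulus below $1$ on $L$ and above $1$ at $z_{j+1}$. Since $\Omega_{j+1}\subset\widetilde W$, we may set $f_{j+1}=P\varphi$.

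*Convergence.* Let $x\in S_j$ and $\|z-x\|\le d(x)/(8\Lambda)$. Then
$$\|z\|\le\rho_j+1,\qquad d(z)\ge \frac{d(x)}2,\qquad \operatorname{dist}(z,E_j)\le\frac{d(x)}{4\Lambda}\le\frac{d(z)}{2\Lambda}.$$
Thus this ball about $x$ lies in $\Omega_j$. It contains $Z(x)$, so $Z(x)\subset L$. As $Z(x)\subset x+N_j$, the function $f_j$ is constant on $Z(x)$ with value $f_j(x)$. By (6),
$$|f_{j+1}(x)-f_j(x)|=\big|P\big(\varphi-f_j(x)\big)(x)\big|\le2^{-j}.$$
The sets $S_j$ increase and their interiors cover $\Omega$. So $f_j$ converges locally uniformly to some $f\in\mathcal O(\Omega)$. Moreover $|f(z_j)|\ge j-1$, so $f$ is unbounded on every $D_k$.

*Non-extendability.* Suppose $G\not\subset\Omega$ is connected and open, and $g\in\mathcal O(G)$ equals $f$ on a component $G_0$ of $G\cap\Omega$. Then $G_0$ has a boundary point $v\in G\setminus\Omega$. The function $g$ is bounded on a ball in $G$ about $v$, say of radius $2\varepsilon$.

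Choose $q_k\in G_0$ with $\|q_k-v\|<\varepsilon$. Then $D_k$ lies in that ball and in $\Omega$, hence in $G_0$. So $f$ is bounded on $D_k$, a contradiction. ∎

## 6. Proof of Corollary C

Only here do we use the following extension theorem of Patyi [P2], which builds on Lempert–Patyi [LP]:

*If $U$ is a convex open subset of a separable Banach space with BAP, every Banach-valued holomorphic map on a closed direct submanifold of $U$ extends holomorphically to $U$.*

The range of $F$ is separable, so by the Banach–Mazur theorem we may take its target to be $C[0,1]$. The space $X\times C[0,1]$ has BAP. By the closure hypothesis, the graph of $F|_\Pi$ is a closed direct submanifold of $U=X\times\{\|y\|<1\}$. Extend $(x,F(x))\mapsto f(x)$ to $\tilde f\in\mathcal O(U,V)$.

Apply Theorem A to $\tilde f$ with the norm $\max\{\|x\|/R,\|y\|\}$, where $R>0$ is arbitrary. If $g$ is an entire approximant, then $g(x,F(x))$ is holomorphic on $\Omega$ and approximates $f$ uniformly on $\{\|x\|\le rR,\ \|F(x)\|\le r\}$. ∎
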